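\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\setlist[enumerate,1]{leftmargin=.4in,label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{crl}[thrm]{Corollary}
\newtheorem{lemma}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thrm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathfrak d}
\newcommand{\rr}{\mathbf r}
\newcommand{\kk}{\mathbf k}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\coev}{\mathsf{coev}}
\newcommand{\id}{\mathsf{id}}
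\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A Langlands classification for affine symmetric pairs]{A Langlands classification for quantum affine symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The representation theory of closed spin chains rests on the fact that every finite-dimensional simple module over a quantum loop algebra is the head of a unique ordered product of fundamental modules.
For open chains the quantum loop algebra is replaced by a coideal subalgebra, which in general has no evident highest weight theory.
For every quantum symmetric pair of untwisted affine type, we classify the finite-dimensional simple modules by a Drinfeld polynomial, a set of signs and a discrete module, that is, a module whose K-matrices degenerate only in a fixed annulus.
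We also determine exactly when an open chain of fundamental modules is irreducible.
The proofs use the two coproduct formulas of the tensor K-matrix.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and overview}

The state space of a closed trigonometric spin chain is a tensor product of finite-dimensional modules over a quantum loop algebra $U$.
Three basic theorems describe such modules.
The simple ones are classified by Drinfeld polynomials \cite{CP95}.
Each is the unique simple quotient of a suitably ordered product of fundamental modules \cite{AK97,Ch02,Ka02}.
Finally, a product of simple modules is simple if and only if all its pairwise products are \cite{FM01,He10}.

For an open chain, the role of $U$ is played by a left coideal subalgebra $B\subset U$ which forms a quantum symmetric pair with $U$ \cite{Ko14}.
The state space is a $B$-module
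\begin{equation}\label{chain}
V_1\ot\cdots\ot V_n\ot M,
\end{equation}
where the $V_k$ are $U$-modules and the $B$-module $M$ carries the boundary degrees of freedom.
The K-matrix is a $B$-linear map which replaces a site $V$ by its reflection $V^\psi$.
Universal K-matrices were constructed in \cite{AV22,AV25a,AV25b}.
Cooper, Vlaar and Weston \cite{CVW} showed that their coproduct formula turns statements about tensor products of modules into factorization identities for K-operators.

No counterpart of the three theorems above has been available for general $B$.
The usual arguments start from highest weight vectors, whereas the generalized q-Onsager algebras \cite{BB10}, for instance, contain no nonscalar element of the Cartan subalgebra of $U$.
The simple modules are known for the q-Onsager algebra and its augmented version \cite{IT10} and for the symplectic twisted q-Yangian \cite{GM10}; for twisted Yangians see \cite{Mo07,KN12}.
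Drinfeld presentations \cite{LW21} have led to boundary q-characters, see \cite{ALPV} and references therein.
Appel and Vlaar \cite{AV25a} proved that a simple $U$-module stays simple over $B$ for a generic spectral parameter.
They also showed that a pole of the K-matrix forces reducibility, and that the converse can fail.

\subsection{Present work}

We prove boundary versions of the three theorems, uniformly for all generalized Satake diagrams of untwisted affine type.
Each fundamental $U$-module $V$ has a real \emph{exponent} $\eps(V)$; for $|q|\ne1$ it is a normalized logarithm of the modulus of the spectral parameter.
The reflection $V^\psi$ and the dual $V^+$ satisfy
\[
\eps(V^\psi)=-\eps(V),\qquad \eps(V^+)=\eps(V)+h
\]
for a constant $h>0$.
Let $\cS$ be the finite set of fundamental modules with $V^\psi\cong V$.
From each remaining pair $\{V,V^\psi\}$ choose one member with $\eps\ge0$, and let $\cP$ be the set of chosen modules.

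A finite-dimensional simple $B$-module $T$ is called \emph{tempered} if $V^+\ot T$ is simple for all $V\in\cP$.
It is called \emph{discrete} if this holds for all $V\in\cP\cup\cS$.
So the K-matrices of such a module degenerate only in the annulus $|\eps|\le h$.
Our main result is the following.

\begin{thrm}\label{thm:A}
Let $W$ be a simple $U$-module all of whose fundamental factors lie in $\cP$, and let $T$ be tempered.
Then $W\ot T$ has a unique simple quotient.
Every finite-dimensional simple $B$-module arises in this way from exactly one pair $(W,T)$.
\end{thrm}

The tempered modules are in turn described by the discrete ones.
For $V\in\cS$ we attach to the K-matrix on $V\ot T$ an integer $\nu(V,T)\ge0$, see \eqref{nu}.

\begin{thrm}\label{thm:B}
The tempered modules are partitioned into packets indexed by pairs $(T,(n_V)_{V\in\cS})$ with $T$ discrete and $n_V\in\Z_{\ge0}$.
The members of a packet are quotients of $\big(\bigotimes_{V\in\cS}V^{\ot n_V}\big)\ot T$.
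There are $2^r$ of them, where
\[
r=\#\{V\in\cS \mid 1\le\nu(V,T)\le n_V\}.
\]
\end{thrm}

The irreducibility of an open chain is decided by one-site and two-site conditions.

\begin{thrm}\label{thm:C}
Let $V_1,\dots,V_n$ be fundamental modules and $M$ a finite-dimensional simple $B$-module.
Consider the conditions
\begin{equation}\label{conditions}
V_k\ot M \text{ is simple for all } k,\qquad V_k\ot V_l^\psi \text{ is simple for all } k\ne l.
\end{equation}
\begin{enumerate}
\item If \eqref{conditions} holds and $W$ is the simple $U$-module with fundamental factors $V_1,\dots,V_n$, then $W\ot M$ is simple.
\item The chain \eqref{chain} is simple if and only if \eqref{conditions} holds and $V_k\ot V_l$ is simple for all $k\ne l$.
\end{enumerate}
\end{thrm}

The one-site condition is read off from the K-matrix (Corollary \ref{crl:onesite}).
As with the Langlands classification for reductive groups, the discrete modules are an input to Theorems \ref{thm:A} and \ref{thm:B}.
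We do not list them; see Section \ref{sec:discussion}.

Several ideas come from earlier work.
The statements are modelled on the Langlands classification, the theory of R-groups and Kato's irreducibility criterion \cite{Kat81}; for classical $p$-adic groups compare \cite{LT20,AM23}.
Testing a module containing the site $V$ against a second copy of $V$ is the method of Kang, Kashiwara, Kim and Oh \cite{KKKO}.
The invariant $\dd$, and its use to remove extremal factors, follow the bulk theory of Kashiwara, Kim, Oh and Park \cite{KKOP20,KKOP24}.
Two steps need new arguments.
One is the analysis of the sites $V\in\cS$, where the leading term of the K-matrix does not suffice.
The other is Proposition \ref{prop:reduction}, which shows, without highest weights, that removing an extremal site creates no singularities further out.

\subsection{Outline}

Sections \ref{sec:R} and \ref{sec:K} collect the properties of R-matrices and tensor K-matrices.
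In Section \ref{sec:onesite} we study the effect of adding or removing one site.
Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:classification}, and Theorem \ref{thm:C} in Section \ref{sec:irreducibility}.
Section \ref{sec:discussion} discusses what remains open.

\section{Quantum loop algebras and their R-matrices}\label{sec:R}

\subsection{Finite-dimensional modules}

Let $\mathfrak g$ be a complex simple Lie algebra and let $q\in\C^\times$ be transcendental.
Let $U$ be the quantum loop algebra of $\mathfrak g$, with Drinfeld--Jimbo generators $e_i,f_i$ and group-like elements $k_\lambda$ for $\lambda$ in the weight lattice.
The coproduct and the universal R-matrix $\mathcal R$ are as in \cite[Sec.~2]{CVW}.
Let $\Sigma_z$ be the principal grading shift, $e_i\mapsto ze_i$, $f_i\mapsto z^{-1}f_i$, and write $V_z$ for the pullback of $V$ along $\Sigma_z$.
All modules are finite-dimensional, and $\cC$ is the category of type 1 $U$-modules.

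The fundamental modules are denoted $V_i(a)$, $a\in\C^\times$.
By \cite{CP95}, the simple objects of $\cC$ correspond to finite multisets of fundamental modules.
We write $L(V_1,\dots,V_n)$ for the simple module with \emph{fundamental factors} $V_1,\dots,V_n$.
It is a subquotient of their tensor product.

Each $V\in\cC$ has duals $V^\pm$, with evaluation and coevaluation maps
\[
V\ot V^+\to\C,\quad \C\to V^+\ot V,\qquad V^-\ot V\to\C,\quad \C\to V\ot V^-.
\]
Let $h$ be the dual Coxeter number times the lacing number of $\mathfrak g$.
Then $V_i(a)^+\cong V_{i^*}(aq^{\varsigma h})$, where the sign $\varsigma$ depends only on conventions.
Fix a group homomorphism $\eps_0:\C^\times\to\mathbb R$ with $\eps_0(q)=\varsigma$.
Set $\eps(V_i(a))=\eps_0(a)+\text{const}$; the constant is fixed in Section \ref{sec:reflection}.
Thus $\eps(V^+)=\eps(V)+h$.

\subsection{Renormalized R-matrices}

Let $\cO\subset\C(z)$ be the local ring at $z=1$.
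Call a rational matrix \emph{primitive} if it is regular and nonzero at $z=1$.
A \emph{renormalization} of a matrix over $\C((z))$ is a primitive rational scalar multiple of it.
If it exists, it is unique up to a unit of $\cO$.

Composing $(\Sigma_z\ot\id)(\mathcal R)$ with the flip gives an intertwiner $\check R_{V,W}(z):V_z\ot W\to W\ot V_z$.
It is a power series whose constant term is the flip times an invertible diagonal matrix.
For simple $V,W$ the intertwiner is unique up to a scalar, so it has a renormalization $R_{V,W}(z)$.
Put $\rr_{V,W}=R_{V,W}(1)$.
The product $R_{W,V}(z^{-1})R_{V,W}(z)$ is a scalar, and $\dd(V,W)$ denotes its order of vanishing at $z=1$.
We have $\dd(V,W)=\dd(W,V)=\dd(V^+,W^+)$, and $\dd(V,W)=0$ if and only if $\rr_{V,W}$ is invertible.

We use the following known results.
Parts (i) and (iv) are in \cite{Ka02,KKKO} and part (iii) is in \cite{Ch02,Ka02}.
Part (ii) is read off from the denominators of the fundamental R-matrices, see \cite{FM01,OS19,FO21}.

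\begin{thrm}\label{thm:bulk}
Let $V,W,V_1,\dots,V_n$ be fundamental.
\begin{enumerate}
\item $V\ot W$ is simple if and only if $\dd(V,W)=0$. We may normalize $\rr_{V,V}=1$.
\item For all $i,j$, the set $\{a\mid \dd(V_i(a),V_j(1))>0\}$ is nonempty, is stable under inversion, and consists of powers $q^s$ with $s\in\Z$, $0<|s|\le h$.
If $\eps(W)=\eps(V)+h$, then $\dd(V,W)$ equals $1$ for $W\cong V^+$ and $0$ otherwise.
\item If $\eps(V_1)\ge\dots\ge\eps(V_n)$, the head of $V_1\ot\cdots\ot V_n$ is $L(V_1,\dots,V_n)$.
\item For any simple $L\in\cC$, the heads of $V\ot L$ and $L\ot V$ are simple. They are the images of $\rr_{V,L}$ and $\rr_{L,V}$, respectively.
\end{enumerate}
\end{thrm}

In particular, for fundamental modules,
\begin{equation}\label{unmixed}
\eps(W)\ge\eps(V),\quad W\not\cong V\qquad\Longrightarrow\qquad \dd(W^+,V)=0.
\end{equation}
The next lemma is also standard.

\begin{lemma}\label{lem:between}
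Let $V,W$ be fundamental with $\eps(V)<\eps(W)$ and $\dd(V,W)>0$.
Then the head of $V\ot W$ is $L(Z_1,\dots,Z_t)$, where each $\eps(Z_l)-\eps(V)$ is an integer strictly between $0$ and $\eps(W)-\eps(V)$.
\end{lemma}

\begin{proof}
Let $a$ and $aq^s$, $s>0$, be the two spectral parameters.
By \cite[Sec.~6]{FM01}, each monomial in the q-character of $V_i(a)$ other than the highest one is right-negative and involves only parameters $aq^t$ with $t>0$.
Hence a dominant monomial of $V\ot W$ other than the highest one is the highest monomial at $aq^s$ times a right-negative monomial whose only negative factor it cancels.
So it involves only parameters $aq^t$ with $0<t<s$.
The remaining composition factor $L(V,W)$ occurs once.
By Theorem \ref{thm:bulk} (iii) and (iv) it is the proper submodule $\im\rr_{W,V}$, so it is not the simple head of $V\ot W$.
\end{proof}

\subsection{Entries of R-matrices}

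The \emph{entries} of a linear map $x:Y\ot A\to Y'\ot A'$ are the maps $(\xi\ot1)\,x(y\ot\cdot):A\to A'$, where $y\in Y$ and $\xi$ is a linear form on $Y'$.
Let $\cE(x)$ be their span, taken over $\cO$ if $x$ has coefficients in $\cO$.
For a subspace $S\subseteq Y\ot A$, let $\supp S$ be the smallest subspace of $A$ with $S\subseteq Y\ot\supp S$.
Note that
\begin{equation}\label{supp}
(\Hom(Y,Y')\ot1)\,S=Y'\ot\supp S.
\end{equation}
We identify $\Hom(W,V)$ with $V\ot W^-$.

\begin{lemma}\label{lem:entries}
Let $V,W$ be fundamental.
\begin{enumerate}
\item If $\dd(V^+,W)=0$, then $\cE(\rr_{V,W})=\Hom(W,V)$.
\item $\cE(\rr_{V^-,V^+})$ is the kernel of $\ev:V^-\ot V\to\C$.
\item Write $R_{V,V}(z)=1+(z-1)H+\cdots$. The operators $(\varphi\ot\id)(H)$, where $\varphi\in\End(V)^*$ and $\varphi(1)=0$, span $\End(V)$ together with $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Composing $R_{V,W}(z)$ with evaluation and coevaluation gives a primitive intertwiner $W^-\ot V_z\to V_z\ot W^-$ whose image is $\cE(R_{V,W}(z))$.
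By uniqueness it equals $R_{W^-,V}(z^{-1})$ up to a unit.
This proves (i).

Taking $W=V$ shows that $\rr_{V^-,V}$ is a nonzero multiple of $\coev\circ\ev$.
Since $\dd(V^-,V)=1$, all elementary divisors of $R_{V^-,V}$ over $\cO$ are $1$ or $z-1$.
This has two consequences.
First, $\im\rr_{V,V^-}=\ker\rr_{V^-,V}=\ker\ev$, which is (ii).
Second, the derivative of $R_{V^-,V}$ maps $\ker\ev$ onto $\End(V)/\C1$, which is (iii).
\end{proof}

\section{Quantum symmetric pairs and their tensor K-matrices}\label{sec:K}

\subsection{The tensor K-matrix}

Let $(X,\tau)$ be a generalized Satake diagram on the affine Dynkin diagram of $\mathfrak g$.
Let $B\subset U$ be an associated quantum symmetric pair subalgebra \cite{Ko14,AV22}, turned into a left coideal by the unitary antipode as in \cite[Sec.~3]{CVW}.
We include in $B$ all $k_\lambda$ with $w_X\tau(\lambda)=-\lambda$, where $w_X$ is the longest element of the Weyl group of $X$.

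Let $\psi$ be the composition of $\tau$ with the Chevalley involution.
It is an involutive algebra automorphism and coalgebra antiautomorphism, and $\psi\Sigma_z=\Sigma_{1/z}\psi$.
Write $V^\psi$ for the pullback of $V$, and identify $(V\ot W)^\psi$ with $W^\psi\ot V^\psi$.
Then $V^{+\psi}\cong V^{\psi-}$.

After applying some $\Sigma_a$ to $B$, we may assume that its parameters are normalized as in \cite{AV25a}.
Then the semi-standard universal K-matrix $\mathcal K$, whose twist is $\psi$, acts on $\cC$ as a formal Laurent series.
The tensor K-matrix is $\K=(\id\ot\psi)(\mathcal R)\cdot(\mathcal K\ot1)\cdot\mathcal R$.
The following theorem contains everything we need about $B$; see \cite{AV25b} and, for a summary, \cite{AV24}.

\begin{thrm}\label{thm:AV}
For $V\in\cC$, the tensor K-matrix defines an element $\K_V(z)$ of $(\End(V)\ot B)((z))$, natural in $V$ and equal to $1$ for trivial $V$.
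For each $B$-module $A$ it acts as an isomorphism of $B$-modules
\[
\K_{V,A}(z):V_z\ot A\to (V^\psi)_{1/z}\ot A
\]
over $\C((z))$, and
\begin{align}
\K_{V,W_w\ot A}(z)&=(\check R_{W,V^\psi}(zw)\ot1)\,(1\ot\K_{V,A}(z))\,(\check R_{V,W}(z/w)\ot1),\label{K1}\\
\K_{V\ot W,A}(z)&=(1\ot\K_{V,A}(z))\,(\check R_{V,W^\psi}(z^2)\ot1)\,(1\ot\K_{W,A}(z)).\label{K2}
\end{align}
\end{thrm}

\subsection{Reflections of fundamental modules}\label{sec:reflection}

The map $\psi$ acts on weights by an automorphism of the root system, and it inverts spectral parameters.
So $V_i(a)^\psi\cong V_{i'}(c_i/a)$ for some $i'$ and $c_i$.
It also preserves $\dd$.
Hence $a\mapsto (c_i/c_j)a^{-1}$ maps the set in Theorem \ref{thm:bulk} (ii) for $(i,j)$ onto the one for $(i',j')$.
Both sets are finite, nonempty, inversion-stable subsets of $q^\Z$, so $c_i=c_j=:c$.
We normalize
\[
\eps(V_i(a))=\eps_0(a)-\tfrac12\eps_0(c),
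\]
so that $\eps(V^\psi)=-\eps(V)$.

Define $\cS$ and $\cP$ as in the introduction.
Fix a total order $\succ$ on $\cP\cup\cS$ along which $\eps$ is weakly increasing and in which $\cS$ lies below $\cP$.
By \eqref{unmixed},
\begin{equation}\label{order}
V'\succ V\qquad\Longrightarrow\qquad \dd(V'^+,V)=\dd(V'^+,V^\psi)=0.
\end{equation}

\begin{defn}
A fundamental module $V$ is \emph{good} if $\dd(V^+,V^\psi)=0$.
\end{defn}

By \eqref{unmixed}, every $V\in\cP$ is good.
If $V$ is good, then so is $V^{+\psi}$.
The modules in $\cS$ are not good.

\subsection{Rationality}

\begin{prop}\label{prop:rational}
Let $V$ be fundamental and $M$ a simple $B$-module.
Then $V_w\ot M$ is absolutely simple over $\C((w))$.
Consequently $\K_{V,M}(z)$ has a renormalization.
\end{prop}

\begin{proof}
Let $\cA$ be the $\C((w))$-span of the image of $B$ in the endomorphisms of $V_w\ot M$.
The coefficients in $z$ of the entries of $\K_{V,V_w\ot M}(z)$ lie in $\cA$.
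This remains true if in \eqref{K1} we replace $\check R_{V,V}(z/w)$ by a scalar multiple which is polynomial in $z/w$ and equals $1$ at $z=w$.
The orders in $w$ of these coefficients are then bounded below, so we may set $z=w$.
Thus $\cA$ contains $(y\ot1)\K_{V,M}(w)$ for every entry $y$ of $\check R_{V,V^\psi}(w^2)$.
These entries span $\Hom(V^\psi,V)((w))$, because those of the constant term span $\Hom(V^\psi,V)$.

Let $S\ne0$ be a submodule of $V_w\ot M$, possibly after a further field extension.
By \eqref{supp}, $S$ contains $V\ot\supp(\K_{V,M}(w)S)$.
The support of a submodule is a submodule, since it is the image under an evaluation map.
As $M$ is simple, this support is all of $M$, so $S=V_w\ot M$.

It follows that the intertwining equation for $\K_{V,M}(z)$ has a one-dimensional solution space.
This equation is defined over $\C(z)$, which gives the last claim.
\end{proof}

\subsection{The invariant $\dd$ at the boundary}

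From now on $Y$ and $V$ are fundamental.
The letter $A$ denotes a nonzero subquotient of a chain \eqref{chain} with fundamental $V_k$ and simple $M$.
By \eqref{K1} and Proposition \ref{prop:rational}, $\K_{Y,A}(z)$ has a renormalization $K_{Y,A}(z)$.
Put $\kk_{Y,A}=K_{Y,A}(1)$, a nonzero $B$-linear map $Y\ot A\to Y^\psi\ot A$.

The product $K_{Y^\psi,A}(z^{-1})K_{Y,A}(z)$ is a scalar.
For simple $A$ this follows from Proposition \ref{prop:rational}, for chains from \eqref{K1}, and it passes to subquotients.
Let $\dd(Y,A)=\dd(Y^\psi,A)$ be its order of vanishing at $z=1$.
Then $\dd(Y,A)=0$ if and only if $\kk_{Y,A}$ is invertible.
By rationality, $\dd(Y,A)>0$ for only finitely many $Y$.

By \eqref{K1}, the product
\begin{equation}\label{product}
(R_{V,Y^\psi}(z)\ot1)\,(1\ot K_{Y,A}(z))\,(R_{Y,V}(z)\ot1)
\end{equation}
is an $\cO$-multiple of $K_{Y,V\ot A}(z)$.
The multiple is a unit if \eqref{product} is nonzero at $z=1$, for instance if two of its factors are invertible there.
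In any case
\begin{equation}\label{subadd}
\dd(Y,V\ot A)\le\dd(Y,V)+\dd(Y^\psi,V)+\dd(Y,A).
\end{equation}
Suppose $K_{Y,A}(z)$ and $K_{Y^\psi,A}(z)$ vanish to orders $s$ and $t$ at $z=1$ on a nonzero subquotient $A'$ of $A$. Then
\begin{equation}\label{subquot}
\dd(Y,A')=\dd(Y,A)-s-t.
\end{equation}

The second coproduct formula gives a crossing relation.

\begin{lemma}\label{lem:crossing}
If $Y$ is good, then $\cE(K_{Y,A}(z))=\cE(K_{Y^{+\psi},A}(z^{-1}))$ inside $\End(A)\ot\cO$.
\end{lemma}

\begin{proof}
Naturality for $\ev:Y\ot Y^+\to\C$, together with \eqref{K2}, gives
\[
(\ev\ot1)(1\ot\K_{Y,A}(z))(\check R_{Y,Y^{+\psi}}(z^2)\ot1)=(\ev\ot1)(1\ot\K_{Y^+,A}(z)^{-1})
\]
as maps $Y\ot Y^{+\psi}\ot A\to A$.
Up to scalars, we may replace the three series by $K_{Y,A}(z)$, $R_{Y,Y^{+\psi}}(z^2)$ and $K_{Y^{+\psi},A}(z^{-1})$.
Since $Y$ is good, the R-matrix is invertible over $\cO$.
Both sides are then primitive, so they agree up to a unit.
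Evaluating on a basis of $Y\ot Y^{+\psi}$ gives the claim.
\end{proof}

Finally we record two consequences of \eqref{product}.

\begin{lemma}\label{lem:image}
The Taylor coefficients at $z=1$ of the entries of \eqref{product} lie in the image of $B$ in $\End(V\ot A)$.
In particular, for $y\in\cE(\rr_{V,V^\psi})$, the operators
\[
(y\ot1)\,\kk_{V,A}\in\End(V\ot A),\qquad \kk_{V,A}\,(y\ot1)\in\End(V^\psi\ot A)
\]
lie in the respective images of $B$.
\end{lemma}

\begin{proof}
The first claim holds because $\K_Y(z)$ has entries in $B((z))$.
For the second, evaluate \eqref{product} at $z=1$ with $Y=V$, first on $V\ot A$ and then on $V^\psi\ot A$.
In each case one of the two R-matrices becomes the identity.
\end{proof}

\begin{lemma}\label{lem:transport}
Suppose $\dd(Y,V)=\dd(V^+,Y^\psi)=0$.
For a linear map $x:Y\ot A\to Y^\psi\ot A$, put $x'=(\rr_{V,Y^\psi}\ot1)(1\ot x)(\rr_{Y,V}\ot1)$.
Then $\supp(\im x')=V\ot\supp(\im x)$.
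\end{lemma}

\begin{proof}
Since $\rr_{Y,V}$ is invertible, $\im x'=(\rr_{V,Y^\psi}\ot1)(V\ot\im x)$.
The support of this space is $(\cE(\rr_{V,Y^\psi})\ot1)\im x$.
Now apply Lemma \ref{lem:entries} (i) and \eqref{supp}.
\end{proof}

\section{Adding and removing one site}\label{sec:onesite}

Throughout this section $M$ is a simple $B$-module.

\subsection{Good sites}

\begin{prop}\label{prop:good}
Let $V$ be good.
Every proper submodule of $V\ot M$ lies in $\ker\kk_{V,M}$, and every nonzero submodule of $V^\psi\ot M$ contains $\im\kk_{V,M}$.
Hence $\im\kk_{V,M}$ is simple, and it is both the head of $V\ot M$ and the socle of $V^\psi\ot M$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:entries} (i), Lemma \ref{lem:image} applies to all $y\in\Hom(V^\psi,V)$.
By \eqref{supp}, a submodule $S\subseteq V\ot M$ therefore contains $V\ot\supp(\kk_{V,M}S)$.
This is all of $V\ot M$ unless $\kk_{V,M}S=0$.
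Similarly, a nonzero submodule $S\subseteq V^\psi\ot M$ contains $\kk_{V,M}(V\ot\supp S)=\im\kk_{V,M}$.
\end{proof}

\subsection{Sites fixed by the reflection}

Let $V\in\cS$ and identify $V^\psi$ with $V$.
Then $\kk_{V,M}$ is an endomorphism of $V\ot M$.
The scalar $K_{V,M}(z^{-1})K_{V,M}(z)$ is invariant under $z\mapsto z^{-1}$, so $\dd(V,M)$ is even.
If $\dd(V,M)=0$ we may normalize $\kk_{V,M}^2=1$; otherwise $\kk_{V,M}^2=0$.
Define
\begin{equation}\label{nu}
\nu(V,M)=\begin{cases}0&\text{if $\kk_{V,M}$ is a scalar},\\ 1+\frac12\dd(V,M)&\text{otherwise}.\end{cases}
\end{equation}

\begin{prop}\label{prop:fixed}
Let $V\in\cS$.
\begin{enumerate}
\item If $\nu(V,M)=0$, then $V\ot M$ is simple.
\item If $\nu(V,M)=1$, then $V\ot M$ is the direct sum of two non-isomorphic simple modules.
\item If $\nu(V,M)\ge2$, then $V\ot M$ is not simple. Its head and its socle are both simple and isomorphic to $\im\kk_{V,M}$.
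\end{enumerate}
\end{prop}

\begin{proof}
Write $K_{V,M}(z)=\kk+(z-1)\kk'+\cdots$.
For $Y=V$ and $A=M$, the product \eqref{product} expands as
\begin{equation}\label{expansion}
1\ot\kk+(z-1)\big((H\ot1)(1\ot\kk)+(1\ot\kk)(H\ot1)+1\ot\kk'\big)+\cdots.
\end{equation}
Let $\cA$ be the image of $B$ in $\End(V\ot M)$.
By Lemma \ref{lem:image}, $\kk\in\cA$.
Apply a form $\varphi$ with $\varphi(1)=0$ to the first leg of \eqref{expansion}.
This removes $\kk'$, and Lemma \ref{lem:entries} (iii) gives
\[
y\kk+\kk y\in\cA\qquad\text{for all } y\in\End(V)\ot1.
\]

Suppose $\kk^2=1$, and let $\pi_\pm\in\cA$ be the eigenprojections of $\kk$.
Then $\pi_\pm y\pi_\pm\in\cA$ for all such $y$.
By \eqref{supp}, a nonzero submodule of $\im\pi_\pm$ contains $\pi_\pm(V\ot M)$.
So each nonzero eigenspace is simple.
An element of $B$ acts on the two eigenspaces by different scalars, so they are not isomorphic.
This proves (i) and (ii).

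Suppose $\kk^2=0$, and let $S\ne0$ be a submodule.
Then $S_0=S\cap\ker\kk$ is nonzero, and $S\supseteq\kk(\End(V)\ot1)S_0=\im\kk$.
It follows that $y\kk S\subseteq S$ for all $y\in\End(V)\ot1$.
Hence $S=V\ot M$ unless $\kk S=0$.
This proves (iii).
\end{proof}

\begin{crl}\label{crl:onesite}
Let $V$ be fundamental.
If $V\not\cong V^\psi$, then $V\ot M$ is simple if and only if $\kk_{V,M}$ is invertible.
If $V\cong V^\psi$, then $V\ot M$ is simple if and only if $\kk_{V,M}$ is a scalar.
\end{crl}

\begin{proof}
If $V\ot M$ is simple, the nonzero map $\kk_{V,M}$ is an isomorphism.
If $V\notin\cS$, then $V$ or $V^\psi$ is good, and Proposition \ref{prop:good} gives the converse.
If $V\in\cS$, use Proposition \ref{prop:fixed}.
\end{proof}

\begin{lemma}\label{lem:nu}
Let $V,V'\in\cS$ be distinct, and let $L$ be a simple quotient of $V\ot M$. Then
\[
\nu(V,L)=\max(\nu(V,M)-1,0),\qquad \nu(V',L)=\nu(V',M).
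\]
\end{lemma}

\begin{proof}
If $\nu(V,M)\le1$, the constant term of \eqref{expansion} is a nonzero scalar on $V\ot L$, so $\nu(V,L)=0$.

Let $\nu(V,M)\ge2$, and identify $L$ with $\im\kk$.
The constant term of \eqref{expansion} vanishes on $V\ot L$.
Applying forms $\varphi$ with $\varphi(1)=0$ to the linear term yields all operators $\kk y|_L$, $y\in\End(V)\ot1$.
These are not all zero, because $\kk(\End(V)\ot1)L=L$.
So $K_{V,V\ot M}$ vanishes to order exactly $1$ on $L$, and $\kk_{V,L}$ is not a scalar.
By \eqref{subquot}, $\dd(V,L)=\dd(V,V\ot M)-2=\dd(V,M)-2$.
This proves the first formula.

For the second, note that $\dd(V',V)=\dd(V^+,V')=0$.
So $K_{V',V\ot M}$ is given by \eqref{product} with invertible R-matrices, and $\dd(V',V\ot M)=\dd(V',M)$.
Normalize $\rr_{V,V'}=\rr_{V',V}^{-1}$ and apply Lemma \ref{lem:transport} to $x=\kk_{V',M}-\lambda$, $\lambda\in\C$.
If $x\ne0$, then $x'=\kk_{V',V\ot M}-\lambda$ has image of full support, so it is nonzero on the quotient $L$.
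The case $\lambda=0$ gives $\dd(V',L)=\dd(V',M)$.
The general case shows that $\kk_{V',L}$ is a scalar exactly when $\kk_{V',M}$ is.
\end{proof}

\subsection{Removing a site}

\begin{prop}\label{prop:cancel}
Let $V\in\cP\cup\cS$ and let $L$ be a simple $B$-module.
Up to isomorphism there is exactly one simple $N$ such that $L$ is a quotient of $V\ot N$.
\end{prop}

\begin{proof}
We have $\Hom_B(V\ot N,L)\cong\Hom_B(N,V^+\ot L)$.
So we must show that all simple submodules of $V^+\ot L$ are isomorphic.
If $V\in\cP$, this follows from Proposition \ref{prop:good} applied to the good module $V^{+\psi}$.

Let $V\in\cS$, so that $V^{-\psi}\cong V^+$.
Put $\kk=\kk_{V^-,L}:V^-\ot L\to V^+\ot L$, and let $\cE\subset V^-\ot V$ be the kernel of $\ev$.
Let $N\subseteq V^+\ot L$ be a simple submodule and $p:V\ot N\to L$ the corresponding surjection.
By Lemmas \ref{lem:entries} (ii) and \ref{lem:image},
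\[
\kk(S)\subseteq N,\qquad\text{where } S=(1\ot p)(\cE\ot N)\subseteq V^-\ot L.
\]
The module $(V^-\ot L)/S$ is a quotient of $(V^-\ot V\ot N)/(\cE\ot N)\cong N$.
Hence every composition factor of $\im\kk$ is isomorphic to $N$.
Since $\im\kk$ is nonzero and does not depend on $N$, the claim follows.
\end{proof}

\section{The classification}\label{sec:classification}

\subsection{Extremal singularities}

For a simple $B$-module $M$ and $V\in\cP\cup\cS$, set
\[
m_V(M)=\dd(V^+,M).
\]
Since $V^+\in\cP$, Corollary \ref{crl:onesite} shows that $m_V(M)=0$ if and only if $V^+\ot M$ is simple.
Thus $M$ is discrete if all $m_V(M)$ vanish, and tempered if they vanish for $V\in\cP$.
Call $M$ \emph{$V$-bounded} if $m_{V'}(M)=0$ for all $V'\succ V$.

\begin{prop}\label{prop:reduction}
Let $V\in\cP\cup\cS$, let $N$ be simple, and let $L$ be a simple quotient of $V\ot N$.
\begin{enumerate}
\item If $N$ is $V$-bounded, then $L$ is $V$-bounded and $m_V(L)>0$.
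\item If $L$ is $V$-bounded and $m_V(L)>0$, then $N$ is $V$-bounded and $m_V(N)<m_V(L)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $Y=V^+$ and $A=Y\ot L$, so that $N\subseteq A$.
Note that $Y\in\cP$ and $Y\succ V$.
We use repeatedly that $\dd(Z,Z'^\psi)=0$ whenever $\eps(Z),\eps(Z')\ge h$.

(i) By \eqref{order}, \eqref{subadd} and \eqref{subquot}, every composition factor of $V\ot N$ is $V$-bounded.
Suppose $m_V(L)=0$.
Then $A$ is simple, so $N=A$.
By \eqref{product},
\[
\kk_{Y^+,N}=(\rr_{Y,Y^{+\psi}}\ot1)(1\ot\kk_{Y^+,L})(\rr_{Y^+,Y}\ot1).
\]
Here the first two factors are invertible and the third is not.
So $m_Y(N)>0$, contradicting that $N$ is $V$-bounded.

(ii) The module $A$ is not simple, so $N\subseteq\ker\kk_{Y,L}$ by Proposition \ref{prop:good}.
In the product \eqref{product} for $K_{Y,A}$ both R-matrices are invertible at $z=1$, and $\rr_{Y,Y}=1$.
Hence $\dd(Y,A)=m_V(L)$, and
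\begin{equation}\label{vanish}
K_{Y,A}(z)\text{ vanishes on } N \text{ at } z=1.
\end{equation}
By \eqref{subquot}, $m_V(N)<m_V(L)$.

Now let $V'\succ V$.
By \eqref{subadd}, and since $L$ is $V$-bounded,
\begin{equation}\label{bound}
m_{V'}(N)\le\dd(V'^+,A)\le\dd(V'^+,V^+)=\dd(V',V).
\end{equation}
We show $m_{V'}(N)=0$ in three cases.

\emph{Case 1: $\dd(V',V)=0$.}
This is \eqref{bound}.

\emph{Case 2: $V'=Y$.}
Here $\dd(Y^+,A)\le1$ by \eqref{bound}.
By \eqref{vanish} and Lemma \ref{lem:crossing}, $K_{Y^{+\psi},A}$ also vanishes on $N$ at $z=1$.
So $\dd(Y^+,N)=0$ by \eqref{subquot}.

\emph{Case 3: $\dd(V',V)>0$ and $V'\ne Y$.}
By Theorem \ref{thm:bulk} (ii), $\eps(V')-\eps(V)$ is an integer strictly between $0$ and $h$.
We use induction on it.
Let $E=L(Z_1,\dots,Z_t)$ be the head of $V\ot V'$, as in Lemma \ref{lem:between}.
By adjunction $V'\subseteq V^+\ot E$.
Taking duals, $V'^+$ is a subquotient of
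\[
Z=Z_1^+\ot\cdots\ot Z_t^+\ot Y^+.
\]
By Cases 1 and 2 and the induction hypothesis, $\kk_{Z',N}$ is invertible for each factor $Z'$ of $Z$.

Iterating \eqref{K2} writes $\K_{Z,N}(z)$ as a product of the series $\K_{Z',N}(z)$ and of R-matrices between one factor of $Z$ and the reflection of another.
All factors have exponent greater than $h$, so the renormalizations of these R-matrices are invertible at $z=1$.
Therefore $\K_{Z,N}(z)$ is a scalar multiple of a matrix invertible over $\cO$.
By naturality this matrix is block triangular with respect to any filtration of $Z$ by submodules.
Its diagonal blocks are invertible over $\cO$, so $\kk_{V'^+,N}$ is invertible.
\end{proof}

\subsection{Packets}

\begin{defn}
Let $V_1\succeq\dots\succeq V_n$ in $\cP\cup\cS$ and let $T$ be discrete.
The \emph{packet} $\Pi(V_1,\dots,V_n;T)$ is the set of isomorphism classes of the modules $L_0$ occurring in sequences $L_0,L_1,\dots,L_n=T$ in which each $L_{k-1}$ is a simple quotient of $V_k\ot L_k$.
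\end{defn}

\begin{thrm}\label{thm:packets}
The packets partition the set of isomorphism classes of simple $B$-modules.
If $V$ occurs $n_V$ times among $V_1,\dots,V_n$, then $\Pi(V_1,\dots,V_n;T)$ has $2^r$ elements, where $r=\#\{V\in\cS\mid 1\le\nu(V,T)\le n_V\}$.
These elements are tempered if and only if all $V_k$ lie in $\cS$.
\end{thrm}

\begin{proof}
\emph{Existence.}
Let $L_0$ be simple and not discrete.
Let $V_1$ be the largest $V$ with $m_V(L_0)>0$.
Let $L_1$ be the simple module such that $L_0$ is a quotient of $V_1\ot L_1$, given by Proposition \ref{prop:cancel}.
Repeat as long as the module obtained is not discrete.
By Proposition \ref{prop:reduction} (ii), $V_1\succeq V_2\succeq\cdots$, and each value occurs only finitely often.

Choose a finite set $\Gamma\subset\C^\times$, stable under $a\mapsto c/a$, such that
\[
\Omega=\{V_i(a)\mid a\in\Gamma q^\Z\}
\]
contains every $Y$ with $\dd(Y,L_0)>0$.
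We have $L_k\subseteq V_k^+\ot L_{k-1}$.
So by \eqref{subadd} and Theorem \ref{thm:bulk} (ii), $\Omega$ contains every $Y$ with $\dd(Y,L_k)>0$, for all $k$.
In particular all $V_k$ lie in $\Omega$.
Only finitely many elements of $\Omega$ have exponent in $[0,\eps(V_1)]$.
Hence the process ends with a discrete module.

\emph{Uniqueness.}
Consider a sequence as in the definition, with $n\ge1$.
By Proposition \ref{prop:reduction} (i) and descending induction on $k$, the module $L_{k-1}$ is $V_k$-bounded and $m_{V_k}(L_{k-1})>0$.
So $L_0$ is not discrete, and $V_1$ is the largest $V$ with $m_V(L_0)>0$.
In particular $L_0$ is tempered if and only if $V_1\in\cS$.
By Proposition \ref{prop:cancel}, $L_0$ and $V_1$ determine $L_1$.
By induction, $L_0$ determines $n$, all $V_k$ and all $L_k$.

\emph{Counting.}
Distinct sequences thus give distinct modules $L_0$.
By Propositions \ref{prop:good} and \ref{prop:fixed}, there are two choices for $L_{k-1}$ if $V_k\in\cS$ and $\nu(V_k,L_k)=1$, and one choice otherwise.
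The sites in $\cS$ are added first.
By Lemma \ref{lem:nu}, a given $V\in\cS$ offers two choices exactly once if $1\le\nu(V,T)\le n_V$, and never otherwise.
\end{proof}

The last two statements of Theorem \ref{thm:packets} prove Theorem \ref{thm:B}.

\subsection{Standard modules}

A \emph{standard module} is a chain $V_1\ot\cdots\ot V_n\ot T$ with $V_1\succeq\dots\succeq V_n$ in $\cP$ and $T$ tempered.

\begin{prop}\label{prop:standard}
Every standard module has a simple head.
\end{prop}

\begin{proof}
We use induction on $n$.
Write the module as $V\ot A$, where $V=V_1$ and $A$ has a unique maximal submodule $A_0$.
Write $A=V^{\ot s}\ot A'$, where all sites of $A'$ are $\prec V$.

By \eqref{order} and \eqref{subadd}, $\dd(V^+,A')=0$, so $\kk_{V^{+\psi},A'}$ is invertible.
By Lemma \ref{lem:crossing}, $\kk_{V,A'}$ has the same span of entries.
Hence $\supp(\im\kk_{V,A'})=A'$.
Applying Lemma \ref{lem:transport} $s$ times, we obtain $\supp(\im\kk_{V,A})=A$.
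So the composite
\[
V\ot A\xrightarrow{\ \kk_{V,A}\ }V^\psi\ot A\longrightarrow V^\psi\ot(A/A_0)
\]
is nonzero.

Let $S\subset V\ot A$ be a proper submodule.
By Lemmas \ref{lem:entries} (i) and \ref{lem:image}, $S\supseteq V\ot\supp(\kk_{V,A}S)$.
So $\supp(\kk_{V,A}S)\subseteq A_0$.
Thus the kernel of the composite contains every proper submodule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Order the fundamental factors of $W$ as $V_1\succeq\dots\succeq V_n$.
By Theorem \ref{thm:bulk} (iii), $W\ot T$ is a quotient of the standard module $V_1\ot\cdots\ot V_n\ot T$.
By Proposition \ref{prop:standard} it therefore has a unique simple quotient.
This quotient is obtained from $T$ by tensoring successively with $V_n,\dots,V_1$ and taking heads.

Now let $L_0$ be any simple $B$-module.
The proof of Theorem \ref{thm:packets} attaches to it a unique sequence of sites, in which those from $\cP$ come first.
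Cutting the sequence after the last site from $\cP$ gives the unique pair $(W,T)$.
\end{proof}

\begin{crl}
The classes of the standard modules form a $\Z$-basis of the Grothendieck group of finite-dimensional $B$-modules.
\end{crl}

\begin{proof}
For a simple $L$ let $\mathbf n(L)=(n_V(L))_{V\in\cP}$ record the fundamental factors of the module $W$ attached to it by Theorem \ref{thm:A}.
Compare these vectors lexicographically, starting from the largest $V$.

Let $V\in\cP$, let $N$ be simple and $V$-bounded, and let $L$ be the head of $V\ot N$.
By \eqref{subadd}, $\dd(V^+,V\ot N)\le m_V(N)+1$.
With Proposition \ref{prop:reduction} this gives $m_V(L)=m_V(N)+1$.
By induction, $n_V=m_V$ on all $V$-bounded simple modules.

By \eqref{product}, $K_{V,V\ot N}$ vanishes at $z=1$ on the maximal submodule $\ker\kk_{V,N}$.
By Lemma \ref{lem:crossing}, so does $K_{V^{+\psi},V\ot N}$.
Hence, by \eqref{subquot}, every composition factor $S$ of this submodule is $V$-bounded and satisfies $n_V(S)\le n_V(N)$.

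By induction on the number of sites, the head of a standard module occurs in it once, and all other composition factors have smaller $\mathbf n$.
Fix $\Omega$ as in the proof of Theorem \ref{thm:packets}, containing the sites and all $Y$ with $\dd(Y,T)>0$.
All vectors that arise by iterating are supported on the finitely many elements of $\Omega$ with exponent in $[0,\eps(V_1)]$.
On such vectors the order is well-founded, so the unitriangular transition matrix can be inverted.
\end{proof}

\section{Irreducibility of open spin chains}\label{sec:irreducibility}

\begin{proof}[Proof of Theorem \ref{thm:C}]
(i) We add the sites one at a time, first those in $\cS$ and then the others in order of increasing $|\eps|$.
Let $W'$ be the simple $U$-module whose fundamental factors are the sites added so far, and assume that $N=W'\ot M$ is simple.
Let $V$ be the next site, and let $W$ be the simple module with the factors of $W'$ together with $V$.

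By \eqref{conditions} and Corollary \ref{crl:onesite}, $\kk_{V,M}$ and $\kk_{V^\psi,M}$ are invertible.
The R-matrices between $V^\psi$ and $W'$ are induced from products of R-matrices between $V^\psi$ and the factors of $W'$.
So $\rr_{W',V^\psi}$ and $\rr_{V^\psi,W'}$ are invertible too.
By \eqref{K1},
\begin{align*}
\kk_{V,N}&=(\rr_{W',V^\psi}\ot1)(1\ot\kk_{V,M})(\rr_{V,W'}\ot1),\\
\kk_{V^\psi,N}&=(\rr_{W',V}\ot1)(1\ot\kk_{V^\psi,M})(\rr_{V^\psi,W'}\ot1).
\end{align*}

If $V\in\cS$, then all sites so far have exponent $0$, and $W=V\ot W'$.
The map $\kk_{V,M}$ is a scalar, hence so is $\kk_{V,N}$.
So $W\ot M$ is simple by Corollary \ref{crl:onesite}.

If $V\in\cP$, then $V$ has the largest exponent so far.
By Theorem \ref{thm:bulk} (iii) and (iv), $\im\rr_{V,W'}\cong W$.
Hence $W\ot M\cong\im\kk_{V,N}$, which is simple by Proposition \ref{prop:good}.

If $V^\psi\in\cP$, then $V$ has the smallest exponent so far, and $\im\rr_{W',V}\cong W$.
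Hence $W\ot M\cong\im\kk_{V^\psi,N}$, which is again simple by Proposition \ref{prop:good}.

(ii) If all $V_k\ot V_l$ are simple, then $V_1\ot\cdots\ot V_n$ is a simple $U$-module \cite{FM01}.
So the conditions are sufficient by (i).

Conversely, suppose the chain is simple.
Then $V_1\ot\cdots\ot V_n$ is simple over $U$.
So adjacent sites can be interchanged, and all $V_k\ot V_l$ are simple.
Moving $V_l$ next to $M$ shows that $V_l\ot M$ is simple, and hence isomorphic to $V_l^\psi\ot M$.
The chain with $V_l$ replaced by $V_l^\psi$ is therefore simple as well.
By the same argument, $V_k\ot V_l^\psi$ is simple for all $k\ne l$.
\end{proof}

\begin{rmk}
Take for $B$ the augmented q-Onsager algebra with parameter $\xi$, and let $M$ be trivial.
In the notation of \cite{CVW}, the fundamental modules are $\Pi_z$, with $\Pi_z^\psi\cong\Pi_{1/z}$, and the K-matrix is $\operatorname{diag}(\xi z^2-1,\xi-z^2)$.
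Theorem \ref{thm:C} says that $\Pi_{z_1}\ot\cdots\ot\Pi_{z_n}$ is simple over $B$ if and only if
\[
z_k^2\ne\xi^{\pm1}\ \text{ for all } k,\qquad (z_kz_l^{\pm1})^2\notin\{q^2,q^{-2}\}\ \text{ for all } k\ne l.
\]
This is the type of criterion obtained in rank one in \cite{IT10}.
For $\xi=1$ the renormalized K-matrix at $z=1$ is $\operatorname{diag}(1,-1)$.
It is invertible, yet $\Pi_1$ is reducible.
This is the case $\nu=1$ of Proposition \ref{prop:fixed}.
By Corollary \ref{crl:onesite}, it is the only way in which the K-matrix of a fundamental module can be invertible at a point of reducibility.
\end{rmk}

\section{Discussion}\label{sec:discussion}

Theorems \ref{thm:A} and \ref{thm:B} parametrize the simple $B$-modules by three pieces of data:
\begin{enumerate}
\item a Drinfeld polynomial modulo the reflection $\psi$;
\item a discrete module $T$;
\item a sign for each $V\in\cS$ with $1\le\nu(V,T)\le n_V$.
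\end{enumerate}
The notion of discreteness depends on the choices of $\eps_0$ and $\cP$, and the theorems hold for every such choice.

The determination of the discrete modules remains open.
They play the role of fundamental representations of the boundary.
We expect their dimensions to be bounded for each Satake diagram, but we have not proved this.
A second problem is to compute the multiplicities of simple modules in standard modules.
The Schur--Weyl duality with orientifold KLR algebras \cite{AP23} suggests an answer of Kazhdan--Lusztig type.

Finally, the coideal subalgebra entered the proofs only through Theorem \ref{thm:AV}.
The arguments therefore apply to any left coideal subalgebra of $U$ which has a tensor K-matrix with these properties.

\end{document}
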